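\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\e}{\epsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\bar a}
\newcommand{\hb}{\hat b}
\newcommand{\tb}{\tilde b}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\head}[1]{\medskip\begin{center}\emph{#1}\end{center}\medskip}

\title{Positive curvature on the 7-manifolds $P_k$ and $Q_k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that each of the cohomogeneity one 7-manifolds $P_k$ and $Q_k$ of Grove, Wilking and Ziller has an invariant metric with positive sectional curvature. This gives infinitely many homotopy types of 2-connected positively curved 7-manifolds. It also completes the classification of simply connected cohomogeneity one manifolds with positive curvature.
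\end{abstract}

\maketitle

Closed 2-connected manifolds have a particular place in the study of positive sectional curvature. By the finiteness theorem of Petrunin--Tuschmann \cite{PT} and Fang--Rong \cite{FR}, only finitely many of them occur in a given dimension with a given pinching constant. Fang and Rong conjectured that the pinching assumption can be dropped (see the introduction of \cite{GWZ}). The classical infinite families, those of Aloff--Wallach, Eschenburg and Bazaikin, all have positive second Betti number.

Many new examples have been announced in recent preprints. They include $\Sph^2\times\Sph^2$ \cite{BH}, $\Sph^2\times\Sph^3$ and $\Sph^3\times\Sph^3$ \cite{GFL}, the Gromoll--Meyer sphere \cite{Ou}, all homotopy 7-spheres \cite{HLY}, exotic spheres in higher dimensions \cite{Ga}, and circle bundles over $\Sph^2\times\Sph^2$ \cite{Ot}. To our knowledge, none of this work yields infinitely many 2-connected examples in one dimension. We do not use it here.

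Natural candidates come from symmetry. Grove, Wilking and Ziller \cite{GWZ} showed that a simply connected positively curved cohomogeneity one manifold is either one of the classical examples or one of the 7-manifolds $P_k$, $Q_k$ ($k\ge1$) and $R$. Verdiani and Ziller \cite{VZ} excluded $R$. The manifolds $P_1=\Sph^7$ and $Q_1$, an Aloff--Wallach space, have positive curvature. Grove, Verdiani and Ziller \cite{GVZ}, and independently Dearricott \cite{De}, proved the same for $P_2$, which is an exotic $T_1\Sph^4$ by \cite{Go}. It was conjectured in \cite{GVZ} that all the remaining candidates are positively curved. We prove this conjecture.

\begin{main}\label{A}
For every $k\ge1$, the manifolds $P_k$ and $Q_k$ admit smooth cohomogeneity one metrics with positive sectional curvature.
\end{main}

Our construction covers $P_k$ for $k\ge 3$ and $Q_k$ for $k\ge2$. The other three cases are those just quoted. By \cite[Theorem C]{GWZ}, $P_k$ is 2-connected with $\pi_3(P_k)=\Z_k$. Hence the conjecture of Fang and Rong is false:

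\begin{maincor}
Every finite cyclic group is $\pi_3$ of a closed 2-connected 7-manifold with positive sectional curvature.
\end{maincor}

Combining Theorem \ref{A} with \cite{Ve}, \cite[Theorem A]{GWZ} and \cite{VZ} gives the following classification. Here $E^7_p$ and $B^{13}_p$ are the cohomogeneity one Eschenburg and Bazaikin spaces, and $B^7$ is the Berger space.

\begin{maincor}
A closed simply connected cohomogeneity one manifold has an invariant metric with positive sectional curvature if and only if it is equivariantly diffeomorphic to a rank one symmetric space with a linear action, or to one of $E^7_p$, $B^{13}_p$, $B^7$, $P_k$, $Q_k$ with one of the actions described in \cite{GWZ}.
\end{maincor}

The metrics on $P_2$ in \cite{GVZ,De} are connection metrics modeled on Hitchin's self dual Einstein orbifolds. We proceed differently. We apply a Cheeger deformation \cite{Ch,Mu} by the whole group $S^3\times S^3$ and let its parameter tend to infinity. The limiting curvature condition is \emph{polynomial} in the inverse of the metric and its derivatives. We solve it by explicit functions depending on a small parameter. The resulting metric has a long, almost cylindrical neck, as do the nonnegatively curved metrics of Grove and Ziller \cite{GZ}. Along the neck, the exponential tails coming from the two singular orbits overlap. This splits the problem into one problem for each end, and both can be solved for all $k$ at once.

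Several of the tools are borrowed. Cheeger deformations are used to discard planes with non-commuting momenta in \cite{PW,GVZ}. The inverse of the metric is the main variable in \cite{HT} and in the concavity results of \cite{VZ}. We add 4-forms to the curvature operator following Thorpe and P\"uttmann \cite{Th,Pu}, as in \cite{GVZ}, although we claim only positive sectional curvature for the final metric. Corners are smoothed as in Perelman's gluing lemma \cite{Pe}.

Section 1 describes the manifolds and their smoothness conditions. Section 2 gives the limiting curvature condition, and Section 3 reduces it to $2\times2$ matrices. The metric is defined in Section 4, and positivity is proved in Section 5. The Appendix derives the curvature formula and treats planes at the singular orbits.

\section{The manifolds and their inverse metrics}

Let $G=S^3\times S^3$. In the notation of \cite{GVZ}, the group diagrams $H\subset\{K^-,K^+\}\subset G$ have $K^-=(e^{i\theta},e^{i\theta})\cdot H$ and
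\begin{align*}
P_k:&\quad H=\Delta\{\pm1,\pm i,\pm j,\pm k\}, & K^+&=(e^{j(1+2k)\theta},e^{j(1-2k)\theta})\cdot H,\\
Q_k:&\quad H=\{(\pm1,\pm1),(\pm i,\pm i)\}, & K^+&=(e^{j(k+1)\theta},e^{-jk\theta})\cdot H.
\end{align*}
Put $\ell=2k-1$ for $P_k$ and $\ell=2k$ for $Q_k$. We conjugate the diagram by $(1,i)$, so that the two circles have slopes proportional to $(1,1)$ and $(\ell+2,\ell)$. From now on $\ell\ge4$, and
\[
\delta=\frac1{\ell+1},\qquad \tau=\delta^2\le\frac1{25},\qquad r=1-\tau,\qquad (\rho_1,\rho_2)=(1+\delta,1-\delta).
\]

Let $e_1,e_2,e_3$ be the quaternions $i/2,j/2,k/2$, so that $\fg=\R^3\oplus\R^3$ with the cross product. We use the biinvariant inner product for which these bases are orthonormal. Along a normal geodesic $c:[0,L]\to M$ we consider metrics $dt^2+g_t$ for which the planes spanned by $(e_i,0),(0,e_i)$ are mutually orthogonal. These are $\operatorname{Ad}(H)$ invariant. We write the \emph{inverse} of $g_t$ as $\Psi+R\cdot\operatorname{Id}$, where $R$ is a large constant and
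\[
\Psi=\Psi_1\oplus\Psi_2\oplus\Psi_3,\qquad \Psi_i(t)=\begin{pmatrix}A_i&C_i\\ C_i&B_i\end{pmatrix}.
\]
We regard symmetric matrices as quadratic forms. On $\R^2$ we use
\begin{gather*}
a=x_1+x_2,\qquad b=\delta(x_1-x_2),\qquad \ba=a+b=\rho_1x_1+\rho_2x_2,\\
I=b^2+\tau a^2=2\tau(x_1^2+x_2^2),\qquad N=b^2-\tau a^2=-4\tau x_1x_2 .
\end{gather*}
For $D=\operatorname{diag}(\rho_1,\rho_2)$ we have $a\circ D=\ba$, $b\circ D=b+\tau a$ and $\ba\circ D=(1+\tau)a+2b$.

\begin{lem}\label{smooth}
Let $\Psi$ be smooth on $(0,L)$, put $s=L-t$, and assume the following.
\begin{itemize}
\item[(a)] Near $t=0$, the form $\Psi_1-a^2/(4t^2)$ is smooth and even, and $\Psi_2(t)=\Xi(t)$, $\Psi_3(t)=\Xi(-t)$ for a smooth $\Xi$.
\item[(b)] Near $s=0$, the form $\Psi_2-\ba^2/(4\tau s^2)$ is smooth and even in $s$. Moreover $\Psi_1=\Psi_3$ is smooth, with $A_1,B_1$ even and $C_1$ odd in $s$.
\end{itemize}
Then, for large $R$, $\Psi+R$ defines a smooth invariant metric on $M$.
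\end{lem}

\begin{proof}
Consider a singular orbit at $t=0$ whose circle has coprime slopes $(p,q)$ and meets $H$ in $o$ elements. By \cite[Theorem 6.1]{GVZ}, smoothness amounts to two conditions. First, the collapsing block of $g_t$ is even, its kernel at $t=0$ contains $(p,q)$, and it gives the generator $2(p,q)$ the length $ot+O(t^3)$. Second, the sums and differences of the entries $11$, $22$, $12$ of the other two blocks are $t^n$ times smooth even functions. Here $n=0,\,0,\,2|p-q|/o$ for the sums, and $n=4|p|/o,\,4|q|/o,\,2|p+q|/o$ for the differences.

On the left, $(p,q;o)=(1,1;4)$. On the right, it is $(\ell+2,\ell;4)$ for $P_k$ and $(k+1,k;2)$ for $Q_k$. The first condition follows from the formula for the inverse of a rank one perturbation. The second follows because the parities in (a) and (b) are preserved by inversion.
\end{proof}

\section{The limit of a Cheeger deformation}

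Assume that $\Psi$ is as in Lemma \ref{smooth}. Fix $R_0$ such that $\Psi+R_0$ defines a smooth metric, and measure lengths in this metric. Then $\Psi+R_0+R$ defines its Cheeger deformation by $G$.

The \emph{momentum} $p\in\fg$ of a covector $\bp$ is defined by $\langle p,Z\rangle=\bp(Z^*)$, where $Z^*$ is the action field of $Z\in\fg$. At a regular point $c(t)$ we write $\bp=(p;\alpha)$, with $\alpha=\bp(c')$. Let $K_R(\bp,\bq)$ be the unnormalized sectional curvature of the vectors dual to $\bp,\bq$ in the deformed metric. Put $\omega_Z(\bp,\bq)=\langle\nabla_{\bp}Z^*,\bq\rangle$, computed in the undeformed metric. M\"uter's formula \cite{Mu}, \cite[Proposition 1.2]{Zi} says that, at every point of $M$ and with a suitable sign,
\begin{equation}\label{mueter}
K_R=K_0+\frac{R^3}4|[p,q]|^2+3\max_{Z\ne0}\frac{\big(\omega_Z\pm\frac R2\langle[p,q],Z\rangle\big)^2}{|Z^*|^2+|Z|^2/R}.
\end{equation}
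We say that the pair $\bp,\bq$ \emph{commutes} if $[p,q]=0$. In that case $K_R$ increases to
\[
K_\infty=K_0+3\sup_Z\omega_Z^2/|Z^*|^2,
\]
which can be infinite on a singular orbit.

\begin{prop}\label{crit}
Suppose there is $c_0>0$ such that
\begin{equation}\label{pos}
K_\infty(\bp,\bq)\ge c_0|\bp\wedge\bq|^2
\end{equation}
at all points $c(t)$, $0<t<L$, for all pairs of the form
\begin{equation}\label{special}
\bp=(n,0;\alpha),\qquad \bq=(0,m;\beta),\qquad n,m\in\R^3 .
\end{equation}
Then the deformed metric has positive sectional curvature for large $R$.
\end{prop}

\begin{proof}
Commuting vectors in $\R^3$ are parallel. Thus a dense set of commuting pairs can be brought to the form \eqref{special} by a change of basis in their span. So \eqref{pos} holds for all commuting pairs at regular points. By Lemma \ref{singular} it also holds on the singular orbits.

Suppose that $K_{R_j}(\bp_j,\bq_j)\le0$ for orthonormal pairs, with $R_j\to\infty$. By \eqref{mueter}, $R_j^3|[p_j,q_j]|^2$ is bounded, so $R_j[p_j,q_j]\to0$. A subsequence therefore converges to a commuting orthonormal pair. For fixed $R$ and $Z$, this pair satisfies $K_0+3\omega_Z^2/(|Z^*|^2+|Z|^2/R)\le0$. Hence $K_\infty\le0$, a contradiction.
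\end{proof}

In what follows $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. The components of $\bp\wedge\bq$, for a pair \eqref{special}, are
\[
\xi_k=n_im_j,\qquad \eta_k=n_jm_i,\qquad z_k=n_km_k,\qquad w_k=(\beta n_k,-\alpha m_k)\in\R^2 .
\]
The next formula is derived in the Appendix.

\begin{prop}\label{formula}
Put $d_k=-\det\Psi_k'$ and $\chi_k=A_k+B_k-2C_k$. For a pair \eqref{special},
\[
K_\infty=\sum_k\Big(F_k(\xi_k,\eta_k)+\tfrac12\Psi_k''(w_k)+\tfrac14d_kz_k^2+\alpha E_k^Bn_km_im_j+\beta E_k^Am_kn_in_j\Big),
\]
where
\begin{align*}
F_k(\xi,\eta)={}&C_j^2\,(\Psi_k-\Psi_i)(\xi,-\eta)+C_i^2\,(\Psi_k-\Psi_j)(\eta,-\xi)+C_1C_2C_3(\xi-\eta)^2\\
&+\big[C_iC_j(\chi_i+\chi_j-2\chi_k)-C_k\det(\Psi_i-\Psi_j)\big]\xi\eta\\
&-\tfrac14\big(A_i'B_j'\xi^2-2C_i'C_j'\xi\eta+A_j'B_i'\eta^2\big),\\
E_k^A={}&2C_k(A_i'-A_j')+C_k'(A_i-A_j)+C_i'C_j-C_j'C_i ,
\end{align*}
and $E_k^B$ is obtained from $E_k^A$ by replacing $A$ with $B$.
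\end{prop}

This formula allows us to work with piecewise smooth $\Psi$.

\begin{lem}\label{corner}
Let $\Psi$ be continuous and piecewise smooth near $t_0\in(0,L)$, with $J=\Psi'(t_0+)-\Psi'(t_0-)\ge0$. If \eqref{pos} holds on both sides of $t_0$, then $\Psi$ can be smoothed in a small neighborhood of $t_0$ so that \eqref{pos} still holds, with a smaller $c_0$.
\end{lem}

\begin{proof}
Mollify $\Psi$ near $t_0$. Up to errors tending to $0$ with the mollification parameter, the new derivatives are
\[
(1-\theta)\Psi'(t_0-)+\theta\Psi'(t_0+)\quad\text{and}\quad(1-\theta)\Psi''(t_0-)+\theta\Psi''(t_0+)+\theta'J,
\]
where $0\le\theta(t)\le1$ and $\theta'\ge0$. Now $K_\infty$ is affine and increasing in $\Psi''$. Its part quadratic in $\Psi'$ is $\frac14(\Psi'(p,q)^2-\Psi'(p)\Psi'(q))$, which is nonpositive at $J$. So $K_\infty$ is concave along the segment joining the one-sided data, and the claim follows.
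\end{proof}

\section{Auxiliary 4-forms and reduction to $2\times2$ matrices}

Each cubic monomial in $n,m$ in Proposition \ref{formula} can be written in two ways as a product of components of $\bp\wedge\bq$. Also $\xi_2\eta_2=z_1z_3$. Using these relations is the same as adding a 4-form to the curvature operator.

Define quadratic forms $T_k$ and a bilinear form $\cE$ on $\R^2$ by
\begin{gather*}
T_1(\rho_2\eta,-\rho_1\xi)=F_1(\xi,\eta),\quad T_2(\xi,-\eta)=F_2(\xi,\eta),\quad T_3(\rho_2\xi,-\rho_1\eta)=F_3(\xi,\eta),\\
\cE=\begin{pmatrix}E_2^A/\rho_2&-E_1^B/\rho_2-E_3^A/\rho_1\\ -E_1^A/\rho_1-E_3^B/\rho_2&E_2^B/\rho_1\end{pmatrix}.
\end{gather*}
Let $U_k$ denote the argument of $T_k$ formed from $(\xi_k,\eta_k)$. The free parameters are a number $\nu$ and a bilinear form $\cG$. Given these, put $\cH=\cE-\cG$ and
\[
\Lambda(\xi,-\eta)=(\cG_{21}+E_1^A/\rho_1)\,\xi-(\cG_{12}+E_1^B/\rho_2)\,\eta .
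\]
Comparing coefficients, we find
\begin{equation}\label{blocks}
\begin{aligned}
K_\infty={}&T_1(U_1)+\cH(w_1,U_1)+\tfrac12\Psi_1''(w_1)\\
&+(T_2+\nu N)(U_2)+\Lambda(U_2)\,\ba(w_2)+\tfrac12\Psi_2''(w_2)\\
&+T_3(U_3)+\cG(U_3,w_3)+\tfrac12\Psi_3''(w_3)\\
&+\tfrac14(d_1z_1^2+d_2z_2^2+d_3z_3^2)-4\tau\nu z_1z_3 .
\end{aligned}
\end{equation}
For later use we note that, if $\cG=g_{11}a\otimes\ba+g_{12}a\otimes b+g_{21}b\otimes\ba+g_{22}b\otimes b$, then its contribution to $\Lambda$ is
\begin{equation}\label{LG}
\Lambda_\cG=g_{11}\ba+(g_{12}-g_{21})b-\tau(g_{21}+g_{22})a .
\end{equation}

We call $\Psi$ \emph{admissible} at $t$ if $\Psi_1''$, $\Psi_3''$ and all $d_k$ are positive, and there are $\cG$, $\nu$ and $\gamma>0$ such that $\Psi_2''-\gamma\ba^2$ is positive definite, $64\tau^2\nu^2<d_1d_3$, and the three forms
\begin{gather*}
S_1=2T_1-\cH^T(\Psi_1'')^{-1}\cH,\qquad S_2=2(T_2+\nu N)-\Lambda^2/\gamma,\\
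S_3=2T_3-\cG(\Psi_3'')^{-1}\cG^T
\end{gather*}
are positive definite. Completing squares shows that each line of \eqref{blocks} is then positive definite. Thus admissibility implies \eqref{pos} on compact subintervals of $(0,L)$.

Near the end points we need a uniform estimate. Let $s$ be the distance to the end point. Put $(i,\iota)=(1,a)$ on the left and $(i,\iota)=(2,\ba)$ on the right. Then $|\bp\wedge\bq|^2$ is at most a constant times
\begin{equation}\label{norm}
\sum_k\big(|U_k|^2+|w_k|^2+z_k^2\big)+s^{-2}\Big(z_i^2+\iota(w_i)^2+\sum_{k\ne i}|U_k|^2\Big).
\end{equation}

\section{The metric}

Let $\e>0$ be small and put $t_0=\log(1/\e)$. We define $\Psi$ on three intervals, using the constant forms
\[
\Theta=\ba^2-a^2+3I=3\tau\ba^2+2(1-3\tau)\ba b+(2+3\tau)b^2,\qquad \Omega=\tfrac2r\ba^2-2a^2 .
\]
Note that $\Theta+\ba^2$ is positive definite and that $\Omega$ is a diagonal matrix.

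\head{The interval $(0,t_0]$.}

Put $u=\e e^t\in(0,1]$, $f=1/(4\sinh^2t)$ and $g(u)=7u/(7-3u)$. Define
\begin{equation}\label{left}
\begin{aligned}
\Psi_1&=\Big(f-\frac{\e}{2\cosh t}+\e^2\Big)a^2+6\e^3\cosh t\; I+\e^2\Omega,\\
\Psi_2&=\Xi(t),\qquad\Psi_3=\Xi(-t),\qquad
\Xi(t)=\Big(g(\e e^t)+\frac{2\tau\e^2}r\Big)\ba^2+\e^3e^{-t}\Theta .
\end{aligned}
\end{equation}
For $u$ in a compact subset of $(0,1]$ and $i=1,3$, we have $\Psi_i=\e^2\bar\Psi_i+O(\e^4)$ together with all derivatives, where
\begin{equation}\label{bar}
\begin{aligned}
\bar\Psi_1&=(u^{-2}-u^{-1}+1)\,a^2+3uI+\Omega,\\
\bar\Psi_3&=(2-u)\,a^2+u^{-1}(1-u)^2\,\ba^2+3uI+\Omega .
\end{aligned}
\end{equation}
We multiply these $O(\e^4)$ remainders by a fixed cutoff function of $u$, equal to $1$ for $u\le\frac12$ and to $0$ near $u=1$. Observe that $\bar\Psi_1$ and $\bar\Psi_3$ agree to first order at $u=1$.

\head{The intervals $[t_0,t_1]$ and $[t_1,L)$.}

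Here we set
\begin{equation}\label{right}
\Psi_1=\Psi_3=\e^2\big(-y'a^2+\kappa I+\Omega\big),\qquad
\Psi_2=\Big(\frac1y+\frac{2\tau\e^2}r\Big)\ba^2+\e^4\psi\,\Theta .
\end{equation}
The functions $y,\kappa,\psi$ of $t-t_0$, and the lengths of both intervals, will not depend on $\e$.

On $[t_0,t_1]$ we define $y$ through a parameter $h$, which decreases from $h(t_0)=1$:
\[
y=\tfrac47h^{-2}e^{8-8/h},\qquad y'=-\sqrt{\zeta y},\qquad \zeta=2h-h^2/4 .
\]
Differentiating $y'^2=\zeta y$ gives $y''=h$. We let $t_1$ be the time at which $\zeta$ has decreased from $7/4$ to $16\tau$. Then $8\tau<h\le1$ on $[t_0,t_1]$. We put $\kappa(t_0)=3$ and $\kappa'=3+\sigma(t-t_0)$, where $\sigma>0$ is a small constant.

On $[t_1,L)$ we put $s=L-t$, $s_1=L-t_1$, and
\[
y=4\tau s^2,\qquad \kappa'=4-\frac{s}{2s_1},
\]
with $s_1$ and $\kappa$ determined by continuity. Since $y'^2/y=16\tau$ here, $y$ is $C^1$ at $t_1$. Finally, $\psi$ is the quadratic polynomial on $[t_0,L]$ with $\psi(t_0)=1$, $\psi'(t_0)=-1$ and $\psi'(L)=0$.

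At $t_0$ we have $y=4/7$, $y'=-1$ and $y''=1$, so $\Psi$ is $C^1$ there. At $t_1$ only $\Psi_1'=\Psi_3'$ jumps, and the jump is
\[
\e^2\big[(h-\tfrac{15}2\tau)\,a^2+\tfrac12b^2+O(\sigma)\big]>0 .
\]
Condition (a) of Lemma \ref{smooth} is clear. Condition (b) holds because, up to constants, the diagonal entries of $\e^{-2}\Psi_1$ are $\tau s^2/(2s_1)$, and the off-diagonal entry is exactly $8\tau s$.

By Proposition \ref{crit} and Lemma \ref{corner}, Theorem \ref{A} now follows from the next statement.

\begin{prop}\label{mainprop}
If $\sigma$ is small, and then $\e$ is small, \eqref{pos} holds on each of the three intervals.
\end{prop}

\section{Positivity}

On all three intervals $\Psi_2''$ is a multiple of $\ba^2$ plus a positive multiple of $\Theta$. We always take $\gamma$ so that $\Psi_2''-\gamma\ba^2$ is that multiple of the positive form $\Theta+\ba^2$. For small $\e$ we also have $d_2>0$. Indeed, $\Psi_2'$ is a positive multiple of $\ba^2$ minus a much smaller positive multiple of $\Theta$, and so it is indefinite.

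\head{Leading terms to the right of the neck.}

Suppose that $\Psi_2=g\ba^2+O(\e^2)$ and $\Psi_i=\e^2\bar\Psi_i+O(\e^4)$ for $i=1,3$, where $\bar\Psi_1=\bar C_1a^2+\kappa I+\Omega$. This is the situation in \eqref{bar} and \eqref{right}. Put $y=1/g$ and $Y=g'/g$. Substituting in Proposition \ref{formula} gives the following, up to terms of order $\e^2$:
\begin{equation}\label{lin}
\begin{aligned}
T_1/(\e^2g^2)&=(\bar\Psi_1-\bar\Psi_3)\circ D+\bar C_3N+\tfrac14y'\bar\Psi_3',\\
T_3/(\e^2g^2)&=(\bar\Psi_3-\bar\Psi_1)\circ D+\bar C_1N+\tfrac14y'\bar\Psi_1',\\
\cE(V,U)/(\e^2g)&=(2\partial_t+Y)\big[\bar\Psi_3(DV,U)-\bar\Psi_1(V,DU)\big],\\
(\Lambda-\Lambda_\cG)/(\e^2g)&=(2Y\bar C_1+\bar C_1')\,\ba+(Y\bar C_3-\bar C_3')(\ba-2b),\\
T_2/\e^4&=g\Big[l_1^2+l_1l_3+l_3^2-\Big(\bar C_1\bar C_3+\frac r{4\tau}\det(\bar\Psi_1-\bar\Psi_3)\Big)N\Big]\\
&\qquad-\tfrac14\big(\bar A_1'\bar\Psi_3'+\kappa'\bar C_3'N\big),
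\end{aligned}
\end{equation}
where $l_1=\bar C_1\ba$ and $l_3=\bar C_3(\ba-2b)$. To leading order, $\gamma=g''$.

\head{The interval $[t_0,t_1]$.}

Write $C=-y'$, so that $YC=\zeta$ and $C'=-h$. Then
\[
g''=g^2(2\zeta-h)=\tfrac12g^2h(6-h),\qquad C''=-h'=\frac{Yh^2}{8-2h}.
\]
We first compute with $\sigma=0$. Dropping the normalizing factors in \eqref{lin}, we get
\[
T_1=T_3=\tfrac14C\big[(h-7\tau)a^2+b^2\big],\qquad \cE=\tfrac14h^2(a\otimes b-b\otimes a).
\]
Let $\vartheta=\frac h4\big((h-7\tau)a+hb\big)$ and choose $\cG=-\vartheta\otimes a$. Then $\cH=a\otimes\vartheta$. So $S_1$ and $S_3$ are positive provided that $2T_1-\vartheta^2/C''$ is positive, that is, provided
\[
h-7\tau+h^2<\frac{h(8-h)}{4-h}.
\]
This holds because $8-h-(1+h)(4-h)=(h-2)^2>0$.

Write $\bar\Psi_1'=\lambda'a^2+\kappa'b^2$. Then $\lambda'=-h+\tau\kappa'<0<\kappa'$, so $d_1=d_3=-4\tau\e^4\lambda'\kappa'>0$. For small $\nu_0>0$ the choice $\nu=\e^4(\frac12\lambda'\kappa'+\nu_0)$ satisfies $64\tau^2\nu^2<d_1d_3$, and it gives
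\begin{equation}\label{T2}
(T_2+\nu N)/\e^4=\big[(3+\tau)\zeta-\tfrac14\bar A_1'^2\big]a^2+\nu_0N .
\end{equation}
Since $\bar A_1'=6\tau-h$, the bracket equals $h(6-h)+\tau(\zeta+3h-9\tau)$. Also $\Lambda=\big(h(6-h)+\frac74\tau h\big)a$. Hence $S_2>0$ for small $\nu_0$, provided
\[
\zeta+3h-9\tau>\frac72h+\frac{49\,\tau h}{16(6-h)} .
\]
As $\zeta\ge\frac74h$ and $\tau<\frac h8$, the left side is at least $3.625h$. The right side is less than $3.53h$.

All these inequalities are strict on a compact interval, so they persist for small $\sigma>0$. Then $\bar\Psi_1''=C''a^2+\sigma I>0$. We fix $\sigma$ and conclude that $\Psi$ is admissible on $[t_0,t_1]$ for small $\e$.

\head{The interval $[t_1,L)$.}

Now $C=8\tau s$, $\zeta=16\tau$, $\bar\Psi_1''=I/(2s_1)$, $|\bar A_1'|\le\tau$ and $\lambda'\le-4\tau$. We take $\cG=0$, and $\nu$ as above. Formula \eqref{lin} gives
\[
T_1=T_3=\frac{\e^2I}{16\tau s_1s^2},\qquad \cE=0,\qquad \Lambda=3\e^2g\zeta\,a,\qquad \gamma=\tfrac32g^2\zeta .
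\]
Together with \eqref{T2}, this yields $S_2/\e^4=2\big(16\tau^2-\frac14\bar A_1'^2\big)a^2+2\nu_0N$, which is positive definite for small $\nu_0$.

The errors are uniform up to $s=0$. In $T_1$ and $T_3$, each omitted term containing $g=O(s^{-2})$ contains it once and also has a factor $C_1=O(\e^2s)$. So the error there is $O(\e^4/s)$. In $T_2$ the factor $g$ occurs only with $C_1^2$, and the error is $O(\e^6)$. In $\cE$ and $\Lambda$, all terms containing $g$ are accounted for in \eqref{lin}, and the error is $O(\e^4)$.

Fix $\e$ small. Then $S_1$, $S_3$ and $d_2$ are bounded below by a positive multiple of $s^{-2}$. The quantities $S_2$, $\Psi_1''$, $\Psi_2''-\gamma\ba^2$ and $d_1d_3-64\tau^2\nu^2$ are uniformly positive, and $\cH$ is bounded. Finally, $\gamma$ has order $s^{-4}$ and $\Lambda/\gamma=O(s^2)$. Completing squares in \eqref{blocks}, we see that $K_\infty$ dominates \eqref{norm}. This proves \eqref{pos} on $[t_1,L)$.

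\head{The interval $(0,t_0]$: reduction to two edges.}

Put $X=e^{-2t}$, so that $\e^2=Xu^2$. The functions in \eqref{left} and their $t$-derivatives are rational in $(X,u)$. Their denominators are products of $1\pm X$, $7-3u$ and $7-3Xu$.

We use the coordinate $\hb=ub$ in place of $b$. For $T_3$, $\Psi_1$ and the first argument of $\cE,\cG,\cH$, the coordinates are $(a,\hb)$. For all other forms and arguments they are $(\ba,\hb)$. We normalize by
\begin{gather*}
\hat T_1=\frac{T_1}{Xu^2},\qquad \hat T_2=\frac{T_2}{X^2u},\qquad \hat\Psi_1''=\frac{\Psi_1''}X,\qquad \hat\gamma=\frac\gamma u,\\
(\hat T_3,\hat\Psi_3',\hat\Psi_3'',\hat\cE,\hat\cG,\hat\cH,\hat\Lambda)=\frac1{Xu}(T_3,\Psi_3',\Psi_3'',\cE,\cG,\cH,\Lambda),
\end{gather*}
and we normalize $S_k$ like $T_k$.

We shall see that the normalized forms have finite limits as $u\to0$ with $X$ fixed, and as $X\to0$ with $u$ fixed. Being rational, they then have no poles along $u=0$ or $X=0$, and so they are continuous on $[0,1)\times[0,1]$. The cutoff affects neither the continuity nor the limits.

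As $\e\to0$, the curve $Xu^2=\e^2$ in the square $[0,1]^2$ approaches the union of the edges $u=0$ and $X=0$. It therefore suffices to prove admissibility near each point of these edges, together with a uniform estimate near $(X,u)=(1,0)$.

\head{The edge $u=0$.}

Here $\e\to0$ with $t$ fixed. Write
\[
\Psi_1=\lambda_1a^2+\kappa_1b^2+O(\e^2)\,ab,\qquad \Psi_j=\lambda_j\ba^2+\kappa_jb^2+O(\e^3)\,\ba b\quad(j=2,3).
\]
The leading terms are
\[
\lambda_1=f,\qquad\kappa_1=\tfrac2r\e^2,\qquad \lambda_{2,3}=\e e^{\pm t},\qquad \kappa_{2,3}=(2+3\tau)\e^3e^{\mp t}.
\]
The forms $\Psi_1'$ and $\Psi_1''$ are exactly diagonal in $(a,b)$, with $\lambda_1'<0<\kappa_1'$ and $\lambda_1'',\kappa_1''>0$. Hence $d_1>0$ and $\Psi_1''>0$.

We count $b$ as having order $1/\e$ and put $\Delta=\lambda_2-\lambda_3$. In each $T_k$ the terms of type $f\lambda^2b^2$ or $\lambda^3b^2$ cancel, and the leading terms are
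\begin{align*}
T_1={}&\big[f(\lambda_2^2+\lambda_2\lambda_3+\lambda_3^2)-\tfrac14\lambda_2'\lambda_3'\big]\ba^2-2r\lambda_2\lambda_3\Delta\,\ba b\\
&+\big[r^2\kappa_1\Delta^2+f\Delta(\kappa_3-\kappa_2)-\tfrac14(\lambda_2'\kappa_3'+\kappa_2'\lambda_3')\big]b^2,\\
T_2={}&\big[f^2\Delta-\tfrac14f'\lambda_3'\big]\ba^2-2rf\lambda_3\Delta\,\ba b\\
&+\big[4r^2\lambda_2\lambda_3^2-r^2f\kappa_1\Delta+f^2(\kappa_2-\kappa_3)-\tfrac14f'\kappa_3'\big]b^2,\\
T_3={}&\big[-f^2\Delta-\tfrac14f'\lambda_2'\big]a^2-2f\lambda_2\Delta\,ab\\
&+\big[4\lambda_2^2\lambda_3+f\kappa_1\Delta+r^{-2}\big(f^2(\kappa_3-\kappa_2)-\tfrac14f'\kappa_2'\big)\big]b^2 .
\end{align*}
The operator $2f\partial_t+f'$ annihilates $\sinh t$, and hence the leading terms of $\Delta$ and $\kappa_2-\kappa_3$. Therefore
\begin{align*}
\cE&=-\tfrac32f'(\lambda_2+\lambda_3)\,a\otimes\ba+2(2\lambda_2\lambda_3'+\lambda_2'\lambda_3)\,b\otimes\ba-r\kappa_1\Delta'\,b\otimes b,\\
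\Lambda-\Lambda_\cG&=-2r(\lambda_2'\lambda_3-\lambda_3'\lambda_2)\,b .
\end{align*}

Put $\varphi=1/(1-X)$, so that $f=X\varphi^2$, and put $\tb=r\hb$, $\mu=2/r$ and $\Gamma=(2+3\tau)/r^2$. For $\tau\le1/25$ we have
\begin{equation}\label{const}
2\le\mu\le\Gamma,\qquad \mu^2\le2\Gamma,\qquad 2\mu-\Gamma/2\ge3 .
\end{equation}
On the edge $u=0$ the formulas above become
\begin{align*}
2\hat T_1&=(\tfrac52+6f)\,\ba^2-4(1-X)\,\ba\tb+(2\mu-\tfrac12\Gamma+\Gamma f)(1-X)^2\,\tb^2,\\
2\hat T_2&=\varphi^2\ba^2-4\varphi\,\ba\tb+(8-2\mu\varphi+\Gamma\varphi^2)\,\tb^2,\\
2\hat T_3&=\varphi^2a^2-4\varphi\,a\hb+(8+2\mu X\varphi+\Gamma X^2\varphi^2)\,\hb^2,\\
\hat\cE&=(3+12f)\varphi\,a\otimes\ba-\hb\otimes\big(2\ba+\mu(1+X)\tb\big).
\end{align*}
Moreover $\lambda_1''/X=(4+24f)\varphi^2$, $\hat\gamma=1$, $\hat\Psi_3''=\ba^2+\Gamma\tb^2$ and $\hat\Psi_3'=-\ba^2+\Gamma\tb^2$. In particular $d_3>0$.

Near this edge we take $\nu=0$. We let $\hat\cG$ be $\frac23a\otimes(\varphi\ba+\tb)$ plus the exact part $\hb\otimes(\cdot)$ of $\hat\cE$. Then $\cH=a\otimes\vartheta$ for a linear form $\vartheta$, and $S_1=2T_1-\vartheta^2/\lambda_1''$. Thus the small quantity $\kappa_1''$ does not enter. On the edge,
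\[
\hat\cH=a\otimes\big((\tfrac73+12f)\varphi\ba-\tfrac23\tb\big),\qquad \hat\Lambda=\tfrac23\varphi\ba-\tfrac43\tb .
\]
In the coordinates $(\ba,(1-X)\tb)$, $(\varphi\ba,\tb)$ and $(\varphi a,\hb)$ respectively, we obtain
\begin{align*}
\hat S_1&=\begin{pmatrix}\frac{41/9+28f}{4+24f}&-2+\frac{14/9+8f}{4+24f}\\[2pt] *&2\mu-\frac\Gamma2+\Gamma f-\frac1{9+54f}\end{pmatrix},\qquad
\hat S_2=\begin{pmatrix}\frac59&-\frac{10}9\\[2pt] *&\frac{56}9-2\mu\varphi+\Gamma\varphi^2\end{pmatrix},\\
\hat S_3&=\begin{pmatrix}\frac59-\frac{4(1-X)^2}{9\Gamma}&-\frac23+\frac{2\mu}{3\Gamma}(1-X^2)\\[2pt] *&4+2\mu X\varphi+\Gamma X^2\varphi^2-\frac{\mu^2}\Gamma(1+X)^2\end{pmatrix}.
\end{align*}
By \eqref{const}, the diagonal entries are at least $(\frac{41}{36},\frac{26}9)$, $(\frac59,\frac{38}9)$ and $(\frac13,2)$. The off-diagonal entries have absolute value at most $\frac53$, $\frac{10}9$ and $\frac23$. So all three matrices are positive definite. This gives admissibility near every point $(X,0)$ with $0\le X<1$, including the corner $(0,0)$.

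It remains to examine the poles at $t=0$ for fixed $\e>0$. The only terms of $T_3$ more singular than $t^{-2}$ come from $f^2(\Psi_3-\Psi_2)-\frac14f'\Psi_2'$. Their $t^{-3}$ parts cancel, since $\Psi_2-\Psi_3=2t\,\Xi'(0)+O(t^3)$. The same holds for $T_2$. Next, $(2f\partial_t+f')(\Psi_2-\Psi_3)$ is bounded. Hence $E_1^A$ and $E_1^B$ are bounded, and
\[
\cE=-\tfrac3{2r}f'(C_2+C_3)\,a\otimes\ba+O(1).
\]
It follows that $\cG$ and $\Lambda$ are $O(1/t)$, and that $\vartheta=-\frac3rf'C_2(0)\,\ba+O(1/t)$. Finally,
\[
T_1=\tfrac3{r^2}f\,C_2(0)^2\,\ba^2+O(1),\qquad f'^2/\lambda_1''=\tfrac23f+O(1),
\]
so $S_1$ is bounded.

Thus the rational functions $\hat S_1$, $(1-X)^2\hat S_2$ and $(1-X)^2\hat S_3$ are regular at $(X,u)=(1,0)$. By the formulas above, their values there are
\[
\tfrac76\ba^2+\Gamma\tb^2,\qquad \tfrac59\ba^2+\Gamma\tb^2,\qquad \tfrac59a^2+\Gamma\hb^2 .
\]
So, for fixed small $\e$ and $t$ near $0$, the forms $S_2$, $S_3$ are bounded below by a positive multiple of $t^{-2}$, and so is $d_1=-4\tau\lambda_1'\kappa_1'$. The quantities $S_1$, $\kappa_1''$, $\gamma$, $\Psi_2''-\gamma\ba^2$, $\Psi_3''$, $d_2$, $d_3$ are uniformly positive. Also $\lambda_1''$ has order $t^{-4}$ and $\vartheta/\lambda_1''=O(t)$. Completing squares in \eqref{blocks} shows once more that $K_\infty$ dominates \eqref{norm}.

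\head{The edge $X=0$, $0<u\le1$.}

Here we apply \eqref{lin} to \eqref{bar}, with $y'=-1/u$ and $Y=7/(7-3u)$. We have $g=uY$ and $\hat\gamma=Y^2(2Y-1)$. We remove a factor $Y^2$ from $\hat T_1,\hat T_3,\hat\gamma$ and a factor $Y$ from $\hat\cE,\hat\cG,\hat\cH,\hat\Lambda$. This does not affect the signs of the $S_k$. With $v=1-u$ and $w=2-u$, we find
\begin{align}
\hat T_1&=\begin{pmatrix}v^2+\frac14-\tau u(3-\frac{13}4u+2u^2)&-v^2-\frac u4+\tau(1+\frac34u)\\ *&\frac32-u-\tau(\frac{11}4-u)\end{pmatrix},\notag\\
\hat T_3&\ge\begin{pmatrix}\frac12-\frac u4-uv^2-\tau u(1-3u+\frac{23}4u^2-2u^3)&-v^3+2\tau uv^2\\ *&4-\frac{27}4u+3u^2\end{pmatrix},\label{edge}\\
\hat\Psi_1''&\ge\begin{pmatrix}4-u&0\\0&3u\end{pmatrix},\qquad \hat\Psi_3''\ge\begin{pmatrix}1&u\\u&2\end{pmatrix},\notag\\
\hat\cE&=\begin{pmatrix}4v-Yv^2+\tau u(Yv^2-2+2u^2)&2u^2-Yuw\\ 2u^2-4+Y(1+v^2)&2u-Yw\end{pmatrix}.\notag
\end{align}
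In the three inequalities we have dropped $\tau^2u^2v^2a^2$, $3\tau u^3a^2$ and $3\tau u^2a^2$, respectively. We choose
\[
\nu=\e^4w,\qquad \hat\cG=\frac1{10}\begin{pmatrix}6-6u-4u^2&7-8u\\-20+2u+16u^2&-20+18u\end{pmatrix}.
\]
To leading order,
\[
d_1=12\tau\e^4\,\frac{w-3\tau u^3}u,\qquad d_3=4\tau\e^4\big(2+3\tau+(1-12\tau)u^2\big).
\]
Since $w-3\tau u^3\ge0.88\,w$ and $uw\le1$, we get $64\tau^2\nu^2<d_1d_3$. From \eqref{lin} and \eqref{LG}, the entries of $(7-3u)\hat\cH$ and of $(7-3u)\hat\Lambda=\Lambda_1\ba-\Lambda_2\hb$ are
\begin{align*}
\cH_{11}&=16.8-20u+6u^2-1.2u^3-\tau(7u+8u^2-21u^3+6u^4),\\
\cH_{12}&=-4.9-6.3u+18.6u^2-6u^3,\\
\cH_{21}&=u(-9.4+10.4u-1.2u^2),\qquad \cH_{22}=u(2.4-0.6u),\\
\Lambda_1&=4.2+7u+7u^2+1.2u^3+\tau(23.6u^2-29.2u^3+7.2u^4),\\
\Lambda_2&=9.1+9.1u+8.2u^2-4.8u^3-\tau(14-40.6u+29.2u^2-4.2u^3).
\end{align*}
These decimals are exact.

Next put $\hat l_1=(v^2+u)\ba$, $\hat l_3=(1-\tau v^2)(u\ba-2\hb)$ and $\hat N=\hb^2-\tau(ua)^2$, where $ua=u\ba-\hb$. The normalized form $T_2+\nu N$ is
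\begin{align*}
&Y\big[\hat l_1^2+\hat l_1\hat l_3+\hat l_3^2-w(v^2+u+ruv^2)\hat N\big]
+\big[\tfrac34u(1-\tau+\tau u^2)+uw\big]\hat N\\
&\qquad+\tfrac14(w-6\tau u^3)\big[3\hb^2-(1-u^2)\ba^2-(1-3\tau)(ua)^2\big].
\end{align*}
Consider its terms containing $\tau$. The coefficient of $(ua)^2$ is at least $\tau\big(wv^2+\frac34(w-u)\big)\ge0$. Apart from the terms arising from $\hat l_3$, the coefficient of $\ba^2$ is nonnegative and that of $\hb^2$ is at least $-\frac92\tau u$. The $\tau^2$ term arising from $\hat l_3$ is a square. Hence the form is bounded below by
\begin{align*}
W={}&Y\begin{pmatrix}1-u+3u^2-u^3+u^4&-1-u-u^2\\ *&2+u+2u^2-3u^3+u^4\end{pmatrix}\\
&+\begin{pmatrix}-\frac w4&\frac{uw}4\\ *&1+\frac94u-u^2-\frac92\tau u\end{pmatrix}
-\tau Yv^2\begin{pmatrix}u+u^2+u^3&-1-3u-u^2\\ *&8\end{pmatrix}.
\end{align*}

Let $\underline S_1$ and $\underline S_3$ be obtained from $\hat S_1$ and $\hat S_3$ by using the lower bounds in \eqref{edge}. It suffices to show that the matrices
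\begin{gather*}
M_1=(7-3u)^2(4-u)\,\underline S_1,\qquad M_2=(7-3u)^2\big(2(2Y-1)W-\hat\Lambda^2\big),\\
M_3=100(2-u^2)\,\underline S_3
\end{gather*}
are positive definite. Each is affine in $\tau$, minus squares of linear forms that are affine in $\tau$. So each is concave in $\tau$, and we need only consider $\tau=0$ and $\tau=1/25$.

The entries of the $M_i$ are polynomials in $u$ of degree at most $8$. We expand them in the Bernstein basis:
\[
M_i=\sum_{n=0}^8m_nu^n=\sum_{j=0}^8\binom8ju^j(1-u)^{8-j}M_{i,j},\qquad
M_{i,j}=\sum_{n\le j}\binom jn\binom8n^{-1}m_n .
\]
The table lists the entries $11$, $12$, $22$ of $M_{i,j}$, with errors less than $0.1$.

\begin{center}\small
\begin{tabular}{c|rrr|rrr|rrr}
$j$&\multicolumn{3}{c|}{$M_{1,j}$}&\multicolumn{3}{c|}{$M_{2,j}$}&\multicolumn{3}{c}{$M_{3,j}$}\\ \hline
\multicolumn{10}{c}{$\tau=0$}\\ \hline
0&207.8&$-309.7$&564.0&31.4&$-59.8$&211.2&79.0&$-20.0$&400.0\\
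1&111.2&$-164.9$&424.9&20.1&$-58.4$&240.8&59.0&28.8&272.5\\
2&55.5&$-83.2$&315.0&14.3&$-57.1$&266.5&56.1&49.6&164.6\\
3&27.7&$-42.2$&234.1&12.4&$-54.9$&282.7&66.8&43.8&87.9\\
4&17.3&$-25.6$&176.3&12.9&$-50.0$&283.9&81.9&20.4&46.5\\
5&16.5&$-22.1$&133.9&14.3&$-40.7$&267.0&90.9&$-7.8$&36.7\\
6&19.4&$-23.9$&100.0&16.0&$-25.6$&232.6&85.1&$-27.6$&47.3\\
7&21.9&$-26.0$&70.3&18.6&$-4.9$&185.3&61.3&$-28.8$&59.3\\
8&21.4&$-25.9$&42.8&23.6&19.0&133.4&25.0&$-8.0$&46.0\\ \hline
\multicolumn{10}{c}{$\tau=1/25$}\\ \hline
0&207.8&$-294.0$&520.9&31.4&$-58.2$&189.7&79.0&$-20.0$&400.0\\
1&106.5&$-150.1$&389.7&19.6&$-55.8$&221.1&57.0&32.8&272.5\\
2&49.8&$-69.7$&286.5&13.1&$-53.6$&248.3&53.9&55.3&164.6\\
3&22.0&$-30.0$&211.3&10.3&$-50.5$&265.3&64.4&49.2&87.9\\
4&11.6&$-14.7$&158.1&9.6&$-44.9$&266.8&78.3&24.3&46.5\\
5&10.5&$-12.2$&119.5&9.9&$-35.2$&250.0&84.5&$-5.8$&36.7\\
6&12.9&$-14.9$&88.7&11.1&$-20.5$&215.5&74.9&$-27.0$&47.3\\
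7&15.1&$-18.0$&61.6&14.2&$-0.8$&168.1&48.0&$-28.8$&59.3\\
8&14.7&$-19.2$&36.1&21.2&21.7&116.3&11.0&$-8.0$&46.0
\end{tabular}
\end{center}

Every $M_{i,j}$ is positive definite, even allowing for the rounding error. The closest case is $M_{2,3}$ at $\tau=1/25$, where $10.2\cdot265.2>50.6^2$. For $u\in[0,1]$, $M_i$ is a convex combination of the $M_{i,j}$, and so it is positive definite.

This gives admissibility near every point $(0,u)$ with $0<u\le1$. It completes the proof of Proposition \ref{mainprop}, and of Theorem \ref{A}.\qed

\section{Appendix}

\head{The curvature formula.}

We prove Proposition \ref{formula}. Lift the metric to $(0,L)\times G$, and let $\Phi=\Psi+R$ be its inverse on the orbits. Extend $\bp=(p;\alpha)$ and $\bq=(q;\beta)$ to left invariant 1-forms independent of $t$. In this subsection we write
\begin{gather*}
x=\Phi p,\qquad y=\Phi q,\qquad w=\alpha q-\beta p,\\
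z=[x,y]+\Phi'w,\qquad d_\pm=\tfrac12\big([x,q]\pm[y,p]\big).
\end{gather*}
The dual vector fields are $(x;\alpha)$ and $(y;\beta)$, and their bracket is $(z;0)$. By the Koszul formula, the covariant derivative of $\bq$ along the first field is $\big(d_++\frac12\Phi^{-1}z;\ \frac12\Phi'(p,q)\big)$. The unnormalized sectional curvature is therefore
\begin{align*}
K={}&\tfrac12\Phi''(w)+\alpha\langle[y,q],x\rangle'+\beta\langle[x,p],y\rangle'+\tfrac14\big(\Phi'(p,q)^2-\Phi'(p)\Phi'(q)\big)\\
&+\Phi(d_+)-\Phi([x,p],[y,q])+\langle d_-,z\rangle-\tfrac34\Phi^{-1}(z).
\end{align*}

Now let $[p,q]=0$. Then the first line, the vectors $d_\pm$, $[x,p]$, $[y,q]$, and the vector
\[
\varrho=z-2\Phi d_-=[\Psi p,\Psi q]-2\Psi d_-+\Psi'w
\]
are all independent of $R$. The second line equals
\[
\Phi([x,q],[y,p])-\Phi([x,p],[y,q])-2\langle d_-,\varrho\rangle-\tfrac34\Phi^{-1}(\varrho).
\]
Since $\operatorname{ad}_p$ and $\operatorname{ad}_q$ commute, $\langle[x,q],[y,p]\rangle=\langle[x,p],[y,q]\rangle$. Thus $K_\infty$ is obtained by replacing $\Phi$ with $\Psi$ and deleting the last term.

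Take a pair \eqref{special}, and regard $A,B,C$ as diagonal $3\times3$ matrices. Then $\Psi p=(An,Cn)$ and $\Psi q=(Cm,Bm)$. With $v_1=Cm\times n$ and $v_2=Cn\times m$, the terms of $K_\infty$ without derivatives are
\[
-v_1\cdot Cv_2+v_1\cdot(An\times Cm+Av_1)-v_2\cdot(Cn\times Bm-Bv_2)-(An\times n)\cdot C(Bm\times m).
\]
The $k$-th components of all these cross products involve only the indices $i,j$. Expanding them gives the first two lines of $F_k$. The terms quadratic in $\Psi'$ give the third line of $F_k$ and the terms $\frac14d_kz_k^2$. The coefficient of $\alpha$ among the terms linear in $(\alpha,\beta)$ is
\[
2\det(B'm,m,Cn)+\det(Bm,m,C'n)+\det(C'm,Cm,n)=\sum_kE_k^Bn_km_im_j .
\]
The coefficient of $\beta$ follows by symmetry.\qed

\head{Planes at the singular orbits.}

\begin{lem}\label{singular}
If \eqref{pos} holds for all commuting pairs at regular points, then it holds for all commuting pairs on the singular orbits.
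\end{lem}

\begin{proof}
Let $s$ be the distance along $c$ to the singular orbit. Its isotropy algebra is spanned by $Z=(o_1e_i,o_2e_i)$, with $o_1o_2\ne0$. The field $Z^*/s$ extends smoothly to $s=0$ as a normal vector orthogonal to $c'$. So, up to and including $s=0$, a covector $\bp$ has as coordinates the part of $p$ orthogonal to $Z$, the number $\alpha_p=\bp(c')$, and the number $\nu_p=\bp(Z^*/s)$. At $s=0$ we have
\[
\omega_Z(\bp,\bq)=c_1(\alpha_p\nu_q-\alpha_q\nu_p)+(\text{a function of }p,q),\qquad c_1\ne0 .
\]
If $\omega_Z\ne0$, then $K_\infty=\infty$. On the set of commuting pairs at $s=0$ with $\omega_Z=0$, the function $K_\infty$ is continuous. It therefore suffices to treat a dense subset of this set.

We may first assume $(\nu_p,\nu_q)\ne0$. If it vanishes, replace it by a small nonzero vector proportional to $(\alpha_p,\alpha_q)$, or by any small nonzero vector if the latter vanishes too. After this, any small change in $\omega_Z$ can be undone by a small change of $\alpha_p$ or $\alpha_q$, which does not affect the momenta.

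Write $p=(x_1n,y_1m)$ and $q=(x_2n,y_2m)$, with unit vectors $n,m$ and with $x,y\in\R^2$. Consider the map
\[
(x,y,n,m)\longmapsto\big(\langle p,Z\rangle,\langle q,Z\rangle\big)=o_1n_ix+o_2m_iy ,
\]
which vanishes at our pair. It is a submersion there unless $n_i=m_i=0$ and $x,y$ are linearly dependent. In that case we perturb $x$ and $y$. So we may assume that it is a submersion.

For small $s>0$ we can now solve $o_1n_ix+o_2m_iy=s(\nu_p,\nu_q)$ near the given point. This yields commuting pairs $\bp_s,\bq_s$ at regular points which converge to $\bp,\bq$. Let $Z_s\to Z$ be an eigenvector for the smallest eigenvalue of the form $W\mapsto|W^*|^2$ at distance $s$. The other eigenvalues stay away from $0$. Changing $\alpha_p$ or $\alpha_q$ by $o(1)$, we arrange that $\omega_{Z_s}(\bp_s,\bq_s)=0$. The supremum defining $K_\infty$ then involves only the other eigenspaces. Hence $K_\infty(\bp_s,\bq_s)\to K_\infty(\bp,\bq)$, and \eqref{pos} passes to the limit.
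\end{proof}

\end{document}
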